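\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\newcommand{\CC}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\bL}{\mathbf L}
\newcommand{\bD}{\mathbf D}
\newcommand{\bU}{\mathbf U}
\newcommand{\bM}{\mathbf M}

\begin{document}
\title{A Two-Term Weyl Law for Resonances of Thin Schottky Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count resonances in large disks for Schottky surfaces all of whose shear coordinates are at least a large number $\ell$. Let $L$ be the total length of the funnel geodesics and $\chi$ the Euler characteristic. For every radius $r\ge e^\ell$ and most rescalings of the coordinates, the smoothed number of resonances in the disk of radius $r$ is
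\[
 \Big(\frac L4-\frac34\log\frac{3125}{2304}\,|\chi|+O\big(|\chi|/\ell+Le^{-c\ell}\big)\Big)r^2,
\]
and to leading order the resonances are equidistributed in the left half of the disk. The corresponding upper bound holds for every such surface. All constants are absolute, so the result is uniform in the topology and over finite covers. The proof combines an explicit triangular factorization of the transfer operator by Wilson polynomials with a Phragm\'en--Lindel\"of argument in which the spectral parameter and the surface vary together.
\end{abstract}
\maketitle

\section{Introduction and statement of main results}

Let $X$ be a geometrically finite hyperbolic surface. Its resonances are the poles of the meromorphically continued resolvent $(\Delta_X-s(1-s))^{-1}$. We write $\mathcal R(X)$ for the multiset of resonances and put
\[
 N_X(r):=\#\{\rho\in\mathcal R(X):|\rho|\le r\},\qquad
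 \widetilde N_X(r):=2\int_0^r\frac{N_X(x)-N_X(0)}{x}\,dx .
\]
If $X$ has finite area and Euler characteristic $\chi$, the Weyl law $N_X(r)\sim|\chi|r^2$ holds \cite{Mu}. A hyperbolic cylinder satisfies $N_X(r)\sim Lr^2/4$, where $L=L(X)$ denotes the sum, over all funnels, of the lengths of the geodesics bounding them.

This article concerns non-elementary \emph{Schottky surfaces}, that is, convex cocompact surfaces of infinite area with $\chi<0$. For these, Guillop\'e and Zworski \cite{GZ1,GZ2} proved that $N_X(r)\asymp r^2$. Borthwick \cite{Bo1} showed that the two classical constants add up to an upper bound,
\begin{equation}\label{borthwick}
 \widetilde N_X(r)\le\Big(\frac L4+|\chi|+o(1)\Big)r^2 .
\end{equation}
Pohl and Soares \cite{PS} used transfer operators to prove that
\begin{equation}\label{ps}
 C_2\,d\,r^2\le N_{\widetilde X}(r)\le C_1\,d\,r^2\qquad(r\ge r_0)
\end{equation}
for every cover $\widetilde X$ of degree $d$, with unspecified constants depending on $X$. They point out three open questions: whether there is a Weyl law in infinite area, whether Borthwick's bounds are sharp, and what the constants in \eqref{ps} mean geometrically. Much of the later work on counting concerns upper bounds in vertical strips; see \cite{Dy,Cu,So}.

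We determine the Weyl constant to two terms for surfaces with long funnel geodesics. The convex core of a Schottky surface can be glued from ideal triangles, with one real \emph{shear coordinate} for each pair of identified sides (Section~\ref{sec:shear}). We call $X$ \emph{$\ell$-thin} if it is given with such coordinates, all of them at least $\ell$. These surfaces occur in every topological type and satisfy $L\ge6|\chi|\ell$. For $\lambda>0$ let $X_\lambda$ be the surface obtained by multiplying all coordinates by $\lambda$, so that $L(X_\lambda)=\lambda L(X)$. Define
\[
 w(X):=\frac{L(X)}4-c_*|\chi|,\qquad c_*:=\frac34\log\frac{3125}{2304}=0.2285\ldots
\]

\begin{thm}\label{thm:main}
There are absolute constants $\ell_*,C,c>0$ and an explicit distribution $\nu$ on $\CC$ with the following property. Let $\ell\ge\ell_*$, let $X$ be $\ell$-thin, and set
\[
 \cE(t):=\frac{t|\chi|}{\ell}+L(X)e^{-c\ell}.
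\]
\begin{enumerate}
\item[(i)] We have $\limsup_{r\to\infty}r^{-2}\widetilde N_X(r)\le w(X)+C\cE(1)$.
\item[(ii)] Let $r\ge e^\ell$ and $t\ge1$. For all $\lambda\in[1,2]$ outside a set of measure at most $e^{-t}$, and all $\varphi\in C^2(\CC)$ supported in $\{|s|\le2\}$,
\[
 \bigg|\frac1{r^2}\sum_{\rho\in\mathcal R(X_\lambda)}\varphi\Big(\frac\rho r\Big)
 -\frac{L(X_\lambda)}{2\pi}\int_{\Rea s<0}\varphi-|\chi|\,\nu(\varphi)\bigg|
 \le C\cE(t)\|\Delta\varphi\|_\infty .
\]
For radial $\varphi$ the two main terms add up to $w(X_\lambda)\int_0^\infty2x\varphi(x)\,dx$.
\end{enumerate}
\end{thm}

Thinness passes to finite covers. Removing the smoothing therefore gives an asymptotic form of \eqref{ps}.

\begin{cor}\label{cor:covers}
Let $X$ be as in Theorem~\ref{thm:main}, let $\widetilde X$ be a cover of finite degree $d$, and let $r\ge e^\ell$. For all $\lambda\in[1,2]$ outside a set of measure at most $e^{-\sqrt\ell}$,
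\[
 N_{\widetilde X_\lambda}(r)=\big(1+O(\ell^{-1/2})\big)\,d\,\frac{L(X_\lambda)}4\,r^2,
\]
with an absolute implied constant.
\end{cor}

\begin{cor}\label{cor:fixed}
Let $X$ be as in Theorem~\ref{thm:main} and let $t\ge1$. For all $\lambda\in[1,2]$ outside a set of measure at most $e^{-t}$,
\[
 \liminf_{r\to\infty}\frac{N_{X_\lambda}(r)}{r^2}-C\cE(t)\le w(X_\lambda)\le
 \limsup_{r\to\infty}\frac{N_{X_\lambda}(r)}{r^2}+C\cE(t).
\]
\end{cor}

Some comments on the scope of these results are in order.
\begin{itemize}
\item The surface with three funnels of equal length $b$ is $b/2$-thin, and rescaling only changes $b$. For this much studied family, $w=3b/4-0.2285\ldots$
\item The coefficient $1/4$ of $L$ in \eqref{borthwick} is optimal in every topological type. The coefficient of $|\chi|$ is not: on thin surfaces the area makes a \emph{negative} contribution. By (i), the law $N_X(r)\sim(L/4+|\chi|)r^2$ fails for every surface whose coordinates lie in $[\ell,e^{c\ell/2}]$, once $\ell$ is large.
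\item Resonances of surfaces with long funnel geodesics have been related to zeta functions of graphs by Weich \cite{We}, Pollicott--Vytnova \cite{PV} and Li--Matheus--Pan--Tao \cite{LMPT}. Those results are perturbative, and for a given surface they describe a bounded part of the plane. Here $r$ has no upper limit. The deviation from the graph model is measured by $|s|e^{-\ell}$ and is arbitrarily large.
\item We do not prove that $N_X(r)/r^2$ converges for an individual surface. The error $\cE(t)$ does not decay with $r$, and the exceptional sets in (ii) and Corollary~\ref{cor:covers} may depend on $r$ and on the cover. Our results say nothing about the fractal Weyl conjecture in strips.
\end{itemize}

Theorem~\ref{thm:main} comes from the following asymptotics for the Selberg zeta function $Z_\lambda$ of $X_\lambda$. The function $\Phi_\lambda$ is elementary and homogeneous of degree two; it is defined in \eqref{Phi}.

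\begin{prop}\label{prop:zeta}
Let $X$ be as in Theorem~\ref{thm:main}, $r\ge e^\ell$ and $t\ge1$. For all $\lambda\in[1,2]$,
\begin{equation}\label{circle}
 \int_0^{2\pi}\big(\log|Z_\lambda|-\Phi_\lambda\big)(re^{i\theta})\,d\theta\le C\cE(1)r^2 .
\end{equation}
For all $\lambda\in[1,2]$ outside a set of measure at most $e^{-t}$,
\begin{equation}\label{area}
 \int_{|s|\le2r}\big|\log|Z_\lambda|-\Phi_\lambda\big|\le C\cE(t)r^4 .
\end{equation}
\end{prop}

The difficulty is the lower bound for $|Z_\lambda|$, which is the determinant of a highly non-normal operator. Near $\Rea s=-k$, the transfer operator amplifies the Taylor coefficients of order below $k$ and damps the others. This division persists along the complex curve $s=\frac12-k+iY/\lambda$. On that curve we divide $Z_\lambda(s)$ by an explicit zero-free function. The logarithm of the quotient is bounded above by a multiple of $|\lambda|^{-5/2}$, and it can be bounded below for very large $\lambda$. The decay is fast enough to carry the lower bound back to $\lambda\in[1,2]$.

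Lower bounds by subharmonicity in a parameter go back to Herman \cite{He} and, for resonances, to Christiansen \cite{Ch}; see also Dinh--Vu \cite{DV}. Our zero-free function is built from determinants evaluated by Andrews \cite{An} and by Ciucu--Eisenk\"olbl--Krattenthaler--Zare \cite{CEKZ} in the enumeration of plane partitions and tilings. The idea of treating such determinants through Meixner--Pollaczek and Wilson polynomials is due to Rosengren \cite{Ro}. We need bounds for the whole triangular factorization, so we derive it in full.

Section~\ref{sec:prelim} contains the background. The factorization is constructed in Section~\ref{sec:LU} and applied along complex curves in Section~\ref{sec:curves}. Proposition~\ref{prop:zeta} is proved in Section~\ref{sec:prop}, and the remaining results in Section~\ref{sec:thm}.

\section{Preliminaries and notation}\label{sec:prelim}

Throughout, $C,c$ and all implied constants are absolute, and $\ell$ is large. Integrals over plane regions are taken with respect to area. We write $(z)_m=z(z+1)\cdots(z+m-1)$.

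\subsection{Shear coordinates}\label{sec:shear}
A trivalent ribbon graph is a finite set $\cH$ of half-edges with two fixed-point-free permutations $\iota$ and $\varrho$, of orders $2$ and $3$, which together act transitively. The edges are the orbits of $\iota$ and the vertices are the orbits of $\varrho$. Given numbers $z_h=z_{\iota h}\ge\ell$, take an ideal triangle for each vertex and glue the triangles along the edges with shears $z_h$. The completion is compact with geodesic boundary, and attaching funnels gives the $\ell$-thin surface $X$. We recall the standard description of its geodesics \cite{Th,Fo}.

Oriented closed geodesics of $X_\lambda$ correspond to cyclic sequences of half-edges in which each $h$ is followed by $\varrho\iota h$ or by $\varrho^{-1}\iota h$. Put $q_h=e^{-\lambda z_h}$, and attach to these two steps the maps
\begin{equation}\label{branches}
 x\mapsto 1+q_hx\qquad\text{and}\qquad x\mapsto\frac{q_hx}{1+q_hx},
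\end{equation}
respectively. If the geodesic has length $l$, the composition of these maps along the cycle has derivative $e^{-l}$ at its attracting fixed point. (This fixes our sign convention for shears.) The funnels correspond to the cycles of $\varrho\iota$. Hence
\[
 n:=\#\cH=6|\chi|,\qquad L:=L(X)=\sum_{h\in\cH}z_h\ge n\ell .
\]
A finite cover of $X$ comes from a cover of the graph with the lifted shears.

\subsection{Selberg zeta function and transfer operator}
The Selberg zeta function $Z_\lambda(s)=\prod_\gamma\prod_{j\ge0}(1-e^{-(s+j)l(\gamma)})$, where $\gamma$ runs over the oriented primitive closed geodesics of $X_\lambda$, extends to an entire function. Its zeros, with multiplicity, are the resonances together with a topological zero of order $(2j+1)|\chi|$ at $s=-j$ for each integer $j\ge0$ \cite{PP,BJP}.

Let $\mathcal L$ act on families $(f_h)_{h\in\cH}$ in the Hardy space of $\{|x|<2\}$ by
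\[
 (\mathcal Lf)_h(x)=q_h^s\Big[f_{\varrho\iota h}(1+q_hx)
 +(1+q_hx)^{-2s}f_{\varrho^{-1}\iota h}\Big(\frac{q_hx}{1+q_hx}\Big)\Big],
\]
where $q_h^s=e^{-s\lambda z_h}$. The maps \eqref{branches} are strict holomorphic contractions of the disk. So $\mathcal L$ is of trace class, and the usual trace computation \cite{Ru,GLZ} gives
\[
 Z_\lambda(s)=\det(1-\mathcal L).
\]
We use this formula to extend $Z_\lambda(s)$ holomorphically to $\Rea\lambda>1/4$.

Expanding in monomials, we view operators as matrices indexed by integers $m,j\ge0$ whose entries are $n\times n$ blocks. Blocks carry the operator norm. Then $\mathcal L=WT$, where the \emph{vertex matrix} $T$ and the block diagonal matrix $W$ are given by
\begin{align*}
 (Tf)_h(u)&=f_{\varrho h}(1-u)+(1-u)^{-2s}f_{\varrho^{-1}h}\Big(\frac{-u}{1-u}\Big),\\
 (W_m\xi)_h&=(-1)^mq_h^{s+m}\xi_{\iota h}\qquad(\xi\in\CC^{\cH}).
\end{align*}
The Fredholm determinant is the limit of the determinants of the finite sections. Cauchy's estimate on $|u|=1/2$ yields
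\begin{equation}\label{cauchy}
 \|T_{mj}\|\le2e^{C|s|}2^{m+j}.
\end{equation}

\begin{lem}\label{lem:crude}
Let $\lambda\in[1,2]$. Then $\log|Z_\lambda(s)|\le CL(1+|s|)^2$ on $\CC$, and $\big|\log|Z_\lambda(s)|\big|\le n$ for $\Rea s\ge1$.
\end{lem}

\begin{proof}
Multiply the $(m,j)$ block of $1-WT$ by $4^{m-j}$, which does not change the determinant. Hadamard's inequality for the rows gives
\[
 \log|Z_\lambda(s)|\le\sum_{h}\sum_{m\ge0}\log\big(1+Ce^{C|s|}8^me^{-\lambda z_h(m-|s|)}\big)\le CL(1+|s|)^2 .
\]
The second bound follows from the Euler product. Indeed, there are at most $n2^m$ cycles with $m$ steps, and each has length at least $m\ell$, since the maps \eqref{branches} have derivative at most $q_h$ on $[0,\infty)$.
\end{proof}

\subsection{The limit function}
Let $\Lambda(z)=\Rea(z\log z)$ on the closed upper half-plane, with $0\le\arg z\le\pi$. For $\Ima s\ge0$ and $x\ge0$ set
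\begin{multline*}
 \psi(s,x):=\Lambda(\tfrac x2)+\Lambda(s+\tfrac x2)+\Lambda(s+\tfrac{3x}2)+\Lambda(2s+\tfrac{3x}2)\\
 -\Lambda(x)-2\Lambda(s+x)-\Lambda(2s+x).
\end{multline*}
The arguments, weighted by their coefficients, add up to zero. Hence $\psi$ is homogeneous of degree one. Since $\Lambda$ is odd on the real axis, $\psi(-k,k)=0$. As $\Lambda$ is locally H\"older continuous of exponent $0.9$, it follows that
\begin{equation}\label{holder}
 |\psi(s,k)|\le CR^{0.1}|s+k|^{0.9}\qquad(|s|\le R,\ 0\le k\le R).
\end{equation}
For $s=-\sigma+iy$ with $\sigma,y\ge0$ define
\begin{equation}\label{Phi}
 \kappa(s):=\int_0^\sigma\psi(s,x)\,dx,\qquad
 \Phi_\lambda(s):=\frac{\lambda L}2\sigma^2+n\kappa(s).
\end{equation}
Extend both functions to be invariant under complex conjugation and to vanish for $\Rea s\ge0$. The distribution in Theorem~\ref{thm:main} is
\[
 \nu(\varphi):=\frac3\pi\int_\CC\kappa\,\Delta\varphi-\int_0^\infty2x\varphi(-x)\,dx .
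\]

\begin{lem}\label{lem:mean}
The function $\kappa$ is homogeneous of degree two and locally Lipschitz. Its mean value over the left half of the unit circle is $(1-c_*)/6$.
\end{lem}

\begin{proof}
Integrating $\psi$ term by term gives $\kappa=\frac12\Rea\sum p\,\xi^2\log\xi$, where $\xi=a\sigma+iby$ and $(p,a,b)$ runs over the columns of
\[
\begin{array}{c|ccccccccc}
p&2&-1&2&2/3&2/3&-2&-1&-2/3&1/3\\
a&1/2&1&-1/2&1/2&-1/2&0&-1&-1&-2\\
b&0&0&1&1&2&1&2&1&2
\end{array}
\]
No polynomial term remains, because $\sum pa^2=\sum pb^2=\sum pab=0$. This proves the first assertion.

Now let $\sigma=\cos\theta$ and $y=\sin\theta$. The mean of $\Rea(\xi^2\log\xi)$ over $0<\theta<\pi/2$ is
\[
 \frac{a^2-b^2}2\log\frac{|a|+b}2+\frac{a^2-b^2}4+\frac{|a|b}2-ab .
\]
For $a\ge0$ this follows by writing $\xi=\frac{a+b}2e^{i\theta}(1+\frac{a-b}{a+b}e^{-2i\theta})$, expanding the logarithm and averaging over $|\theta|<\pi/2$. Replacing $a\ge0$ by $-a$ adds $2\pi ab\sigma y$ to the integrand, and this has mean $2ab$. Finally, $\sum p|a|b=\frac23$, and the logarithmic terms add up to
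\[
 -\log\tfrac34-\tfrac54\log\tfrac54-\log2+\tfrac32\log\tfrac32=\tfrac14\log\tfrac{2304}{3125}.
\]
So the mean of $\kappa$ is $\frac12\big(\frac13+\frac14\log\frac{2304}{3125}\big)=(1-c_*)/6$.
\end{proof}

\section{Triangular factorization of the vertex matrix}\label{sec:LU}

\begin{prop}\label{prop:LU}
For $\Ima s>0$ we have $T=\bL\bD\bU$, where $\bL$ is lower and $\bU$ is upper triangular, both with identity blocks on the diagonal, and $\bD$ is block diagonal. The blocks $\bD_j$ are invertible and holomorphic in $s$, and all blocks of the three factors are normal and commute.

Suppose that $2\le K\le R$, $|s|\le R$ and $\Ima s\ge R/K$. Then
\begin{align}
 \|\bL_{mj}\|,\ \|(\bU^{-1})_{jm}\|&\le\frac{\big(K^C(R+m)\big)^{m-j}}{(m-j)!}&&(j\le m),\label{tri}\\
 \|\bD_{j-1}\bD_j^{-1}\|\le K^C,\qquad\|\bD_j\bD_{j-1}^{-1}\|&\le K^C\,\frac{R+j}j&&(j\ge1).\label{ratio}
\end{align}
Moreover, for $j\le R$ every eigenvalue $D_j$ of $\bD_j$ satisfies
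\begin{equation}\label{pivot}
 \log|D_j|=\psi(s,j)+O(\log R).
\end{equation}
\end{prop}

The unitary map $(\xi_h)\mapsto(\xi_{\varrho h})$ commutes with all blocks of $T$. It therefore suffices to work in its eigenspace for a cube root of unity $\omega$, where $T$ becomes a scalar matrix $T^\omega$. With $e_j=(2s)_j/j!$, the binomial series gives
\begin{equation}\label{genT}
 \sum_{m,j}T^\omega_{mj}e_ju^mv^j=\omega\big[(1-v+uv)^{-2s}+\omega(1-u+uv)^{-2s}\big].
\end{equation}

\subsection{The vertex matrix as a Gram matrix}
Put
\[
 g(\theta):=\frac{\sin(\theta+\pi/3)}{\sin(\pi/3)}=\cos\theta+\frac{\sin\theta}{\sqrt3},
 \qquad u=\frac{\sin\theta}{\sin(\theta+\pi/3)},
\]
and let $v$ correspond to $\theta'$ in the same way. Since $ug(\theta)=\frac2{\sqrt3}\sin\theta$ and $(1-u)g(\theta)=g(-\theta)$, we have
\begin{equation}\label{addition}
 g(\theta)g(\theta')(1-v+uv)=g(\theta-\theta').
\end{equation}
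Define polynomials $p_m$ and a linear functional $M$ on $\CC[x]$ by the power series
\[
 \sum_mp_m(x)u^m=g(\theta)^{2s}e^{x\theta},\qquad
 M(e^{x\theta})=\phi(\theta):=g(\theta)^{-2s}+\omega g(-\theta)^{-2s}.
\]
By \eqref{genT} and \eqref{addition},
\begin{equation}\label{gram}
 T^\omega_{mj}e_j=\omega M\big(p_m(x)p_j(-x)\big).
\end{equation}
We have $g(\theta)^{-2}=1-u+u^2=\frac{\sqrt3}2\,du/d\theta$. Differentiating the generating series in $u$ therefore gives the Meixner--Pollaczek recurrence
\begin{equation}\label{MP}
 (m+1)p_{m+1}=\big(\tfrac{\sqrt3}2x+s+m\big)p_m-(2s+m-1)p_{m-1}.
\end{equation}
In particular, $p_m$ has leading coefficient $(\sqrt3/2)^m/m!$.

\begin{lem}\label{lem:wilson}
For $\Ima s>0$ there are monic polynomials $P_j$ with
\[
 P_{j+1}=(x-\beta_j)P_j-36\alpha_jP_{j-1},\qquad
 M(P_iP_j)=\delta_{ij}(1+\omega)36^j\alpha_1\cdots\alpha_j .
\]
Here $|\beta_j|\le2|s|+2$. For $\omega=1$,
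\begin{align*}
 27\alpha_{2m+1}&=\frac{(m+s)(3m+s)(3m+s+1)(3m+s+2)}{(2m+s)(2m+s+1)},\\
 27\alpha_{2m}&=\frac{m(3m+2s-2)(3m+2s-1)(3m+2s)}{(2m+s-1)(2m+s)},
\end{align*}
and for $\omega\ne1$,
\begin{align*}
 27\alpha_{2m+1}&=\frac{(m+s)(3m+2s)(3m+2s+1)(3m+s+1)}{(2m+s)(2m+s+1)},\\
 27\alpha_{2m}&=\frac{m(3m+2s-1)(3m+s-1)(3m+s)}{(2m+s-1)(2m+s)}.
\end{align*}
\end{lem}

\begin{proof}
By Favard's theorem it suffices to define the $P_j$ by the recurrence and to show that $M(P_j)=0$ for $j\ge1$. These will be identities between rational functions of $s$, so we may take $s>1$ real.

Recall from \cite[\S9.1]{KLS} that for $a,b,c,d>0$, and by continuity also for $a=0$, the monic Wilson polynomials $Q_m(\eta^2)$ are orthogonal for the weight
\[
 \bigg|\frac{\Gamma(a+i\eta)\Gamma(b+i\eta)\Gamma(c+i\eta)\Gamma(d+i\eta)}{\Gamma(2i\eta)}\bigg|^2 .
\]
They satisfy $(\eta^2+a^2)Q_m=Q_{m+1}+(A_m+C_m)Q_m+A_{m-1}C_mQ_{m-1}$, where, with $S=a+b+c+d$,
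\begin{align*}
 A_m&=\frac{(m+S-1)(m+a+b)(m+a+c)(m+a+d)}{(2m+S-1)(2m+S)},\\
 C_m&=\frac{m(m+b+c-1)(m+b+d-1)(m+c+d-1)}{(2m+S-2)(2m+S-1)}.
\end{align*}
We use Chihara's quadratic construction \cite{Chi}. Put $\alpha_{2m+1}=A_m$ and $\alpha_{2m}=C_m$, and define monic polynomials in $\eta$ by
\[
 \hat P_{j+1}=(\eta+(-1)^jia)\hat P_j-\alpha_j\hat P_{j-1}.
\]
By induction, $\hat P_{2m}$ is even and $\hat P_{2m+1}$ is $\eta+ia$ times an even polynomial. Eliminating the odd terms yields the Wilson recurrence, so $\hat P_{2m}=Q_m(\eta^2)$. Thus $M(\hat P_j)=0$ for all $j\ge1$, provided that $\eta$ is an affine function of $x$ with the following properties.
\begin{itemize}
\item[(a)] $M((\eta+ia)f)=0$ for all polynomials $f$ that are even in $\eta$.
\item[(b)] On such $f$, the functional $M$ is a multiple of integration against the Wilson weight.
\end{itemize}
To verify these we use the triplication formula for $\Gamma$, the identities
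\[
 |\Gamma(i\eta)/\Gamma(2i\eta)|^2=4\cosh\pi\eta,\qquad
 |\Gamma(\tfrac12+i\eta)/\Gamma(2i\eta)|^2=4\eta\sinh\pi\eta,
\]
and the Meixner--Pollaczek integral \cite[\S9.7]{KLS}, which reads
\begin{equation}\label{fourier}
 g(\pm\theta)^{-2s}=\mathrm{const}(s)\int_{\mathbb R}|\Gamma(s+3i\eta)|^2e^{\mp\pi\eta}e^{6\eta\theta}\,d\eta .
\end{equation}

For $\omega=1$ take $\eta=x/6$. By \eqref{fourier}, $M$ has the even weight $|\Gamma(s+3i\eta)|^2\cosh\pi\eta$. So (a) and (b) hold with $(a,b,c,d)=(0,\frac s3,\frac{s+1}3,\frac{s+2}3)$.

For $\omega=e^{-2\pi i/3}$ take $\eta=(x+i)/6$ and $s'=s-\frac12$. Then $M(e^{6\eta\theta})=e^{i\theta}\phi(\theta)$. Direct differentiation shows that, up to constant factors,
\begin{align*}
 e^{i\theta}\big(\phi'(\theta)+2is\phi(\theta)\big)&\quad\text{equals}\quad g(\theta)^{-2s-1}-g(-\theta)^{-2s-1},\\
 e^{i\theta}\phi(\theta)+e^{-i\theta}\phi(-\theta)&\quad\text{equals}\quad
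 \frac d{d\theta}\big(g(\theta)^{-2s'}-g(-\theta)^{-2s'}\big).
\end{align*}
The first function is odd and $x+2is=6(\eta+is'/3)$, which gives (a) with $a=s'/3$. By \eqref{fourier}, the second function corresponds to the weight $|\Gamma(s'+3i\eta)|^2\eta\sinh\pi\eta$. This gives (b) with $(a,b,c,d)=(\frac{s'}3,\frac{s'+1}3,\frac{s'+2}3,\frac12)$.

The case $\omega=e^{2\pi i/3}$ is the complex conjugate. In all cases $S=s+1$, and $P_j=6^j\hat P_j$ has the stated coefficients.
\end{proof}

\begin{lem}\label{lem:connection}
Let $(\pi_j)$ and $(\pi'_j)$ be monic polynomials with $\pi_{j+1}=(x-b_j)\pi_j-a_j\pi_{j-1}$ and $\pi'_{j+1}=(x-b'_j)\pi'_j-a'_j\pi'_{j-1}$. Suppose that $|b_j|,|b_j'|\le B$ and $|a_j|,|a'_j|\le B^2$ for $j\le m$. Then $\pi_m=\sum_dc_{m,d}\pi'_{m-d}$ with $|c_{m,d}|\le\binom{3m}dB^d$.
\end{lem}

\begin{proof}
The recurrences give
\[
 c_{j+1,d}=c_{j,d}+(b'_{j+1-d}-b_j)c_{j,d-1}+a'_{j+2-d}c_{j,d-2}-a_jc_{j-1,d-2}.
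\]
The claim follows by induction, as $\binom{3j}d+2\binom{3j}{d-1}+2\binom{3j}{d-2}\le\binom{3j+3}d$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:LU}}
Define unit lower triangular matrices $\bL$ and $\bL'$ by
\[
 p_m(x)=\sum_j\bL_{mj}\frac{(\sqrt3/2)^j}{j!}P_j(x),\qquad
 p_m(-x)=\sum_j\bL'_{mj}\frac{(-\sqrt3/2)^j}{j!}P_j(x).
\]
By \eqref{gram} and Lemma~\ref{lem:wilson}, $T^\omega=\bL\bD\bU$ with $\bU_{jm}=e_j\bL'_{mj}/e_m$ and diagonal entries
\begin{equation}\label{Drec}
 D_0=\omega(1+\omega),\qquad\frac{D_j}{D_{j-1}}=-\frac{27\alpha_j}{j(2s+j-1)}.
\end{equation}
These are rational functions of $s$ with only real zeros and poles.

Our hypotheses give $(R+x)/(3K)\le|s+x|\le R+|x|$ for all real $x\ge-1$. With \eqref{Drec} this proves \eqref{ratio}. It also shows that $|e_{j-1}/e_j|\le CK$ and $|\alpha_j|\le CK^2(R+j)^2$. In view of \eqref{MP}, Lemma~\ref{lem:connection} applies with $B=CK(R+m)$ to any two of the three families $P_j$, $p_j(x)$, $p_j(-x)$, made monic. For $d=m-j$ we have $m!/j!\ge(m/e)^d$. Hence
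\[
 |\bL_{mj}|,\ |(\bL'^{-1})_{mj}|\le\frac{j!}{m!}\binom{3m}dB^d\le\frac{(3eB)^d}{d!},
\]
and \eqref{tri} follows.

Finally, let $\epsilon=0$ if $\omega=1$ and $\epsilon=1$ otherwise. Multiplying out \eqref{Drec} gives
\[
 \frac{D_{2m}}{D_0}=\frac{m!\,(s)_m\,(s+\epsilon)_{3m}\,(2s+1-\epsilon)_{3m}}{(2m)!\,(s)_{2m}\,(s+1)_{2m}\,(2s)_{2m}}.
\]
If $\Ima z\ge1$ or $z=1$, and $|z|,m\le CR$, then comparison with an integral shows that $\log|(z)_m|=\Lambda(z+m)-\Lambda(z)-m+O(\log R)$. This proves \eqref{pivot} for even $j$. Odd $j$ follow from \eqref{ratio}, since $K\le R$. \qed

\section{The zeta function along complex curves}\label{sec:curves}

From now on $r\ge e^\ell$ and $\varepsilon:=e^{-c_1\ell}$, where $c_1\in(0,\frac1{10})$ is a small absolute constant fixed in the next proof. For an integer $k\ge1$ set
\[
 \Pi_k(s,\lambda):=\prod_{m<k}\det(-W_m\bD_m).
\]
This function is holomorphic and has no zeros for $\Ima s>0$.

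\subsection{A determinant estimate}

\begin{prop}\label{prop:det}
Let $k\in[\varepsilon r,3r]$ be an integer and let $Y\in[\varepsilon r,6r]$. Suppose that $|\arg\lambda|\le\pi/4$ and $\frac12\le|\lambda|\le2r^{0.6}$, and put
\[
 s=\frac12-k+\beta+\frac{iY}\lambda .
\]
Assume that either $\beta=0$, or $\beta\in[-\frac12,\frac12]$ and $\lambda\in[1,2]$. Then
\begin{equation}\label{upper}
 \log\bigg|\frac{Z_\lambda(s)}{\Pi_k(s,\lambda)}\bigg|\le\frac{Cnr^2}{\ell\,|\lambda|^{5/2}} .
\end{equation}
For $\beta=0$ and $\lambda=r^{0.6}$ the left-hand side is at least $-n$.
\end{prop}

\begin{proof}
\emph{Step 1: sizes of the factors.} Proposition~\ref{prop:LU} applies with $R=16r$ and $K=32|\lambda|/\varepsilon$, and we have $R/K\le k\le R$. Put
\[
 \tau:=e^{-\ell\Rea\lambda/2},\qquad d_m:=|m-k+\tfrac12|-\tfrac12,\qquad
 E:=\max\{\|\bD_k\|,\|\bD_k^{-1}\|\}.
\]
The curve is chosen so that $\Rea((s+m)\lambda)=(m-k+\frac12+\beta)\Rea\lambda$. Therefore
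\begin{equation}\label{Wbound}
 \|W_m^{\pm1}\|\le\tau^{2d_m+1-2|\beta|},
\end{equation}
with the upper sign for $m\ge k$ and the lower sign for $m<k$. Since $|s+k|\le Cr/|\lambda|$, estimates \eqref{holder} and \eqref{pivot} give
\begin{equation}\label{Ebound}
 \log E\le Cr|\lambda|^{-0.9}.
\end{equation}
Let $A=K^{C_0}$ with $C_0$ a large absolute constant, at least as large as the exponent in \eqref{tri}. We have $\prod_{m<j\le k}(R+j)/j\le(2eK)^{k-m}$, and $(R+j)/j\le 2K$ for $j\ge k$. So \eqref{ratio} implies, with the same sign convention,
\begin{equation}\label{Dbound}
 \|\bD_m^{\pm1}\|\le EA^{d_m+1},\qquad \|\bD_j\bD_m^{-1}\|\le A^{m-j}\quad(j\le m).
\end{equation}
If $c_1$ is small and $\ell$ is large, then $A\le\tau^{-0.1}$ for all admissible $\lambda$. Put $\vartheta:=\tau^{0.3}$.

\emph{Step 2: row and column operations.} Let $J=\lceil4R\rceil$ and take a finite section of $1-WT$ of size greater than $J$. Perform the following operations.
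\begin{itemize}
\item Multiply on the right by the direct sum of the section of $\bU^{-1}$ with indices below $J$ and the identity.
\item For $m<k$, multiply block row $m$ on the left by $-(W_m\bD_m)^{-1}$.
\item Multiply the $(m,j)$ block by $\tau^{d_j-d_m}$.
\end{itemize}
The determinant of the resulting matrix $\bM$ is that of the section divided by $\Pi_k$. We estimate
\[
 \eta_j:=\sum_m\|\bM_{mj}-\delta_{mj}\|
\]
uniformly in the size of the section.

For $j<J$ we have
\[
 \bM_{mj}=\tau^{d_j-d_m}\cdot
 \begin{cases}
 (\bU^{-1})_{mj}-W_m\bL_{mj}\bD_j,&m\ge k,\\
 \bD_m^{-1}\bL_{mj}\bD_j-\bD_m^{-1}W_m^{-1}(\bU^{-1})_{mj},&m<k.
 \end{cases}
\]
Write $d=|m-j|$. In either case the first summand is the identity for $d=0$, and it vanishes unless $d_j-d_m=d$. By \eqref{tri} and \eqref{Dbound} it contributes a block of norm at most $(6R\vartheta)^d/d!$. By \eqref{tri}, \eqref{Wbound} and \eqref{Dbound}, the second summand contributes at most
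\[
 EA\tau^{1-2|\beta|}(A\tau)^{d_m+d_j}\frac{(A^2(6R+d))^d}{d!}
 \le E'\tau^{0.4d_j}\frac{(\vartheta(6R+d))^d}{d!},
\]
where $E':=E\tau^{0.4-2|\beta|}$. Here we used $d\le d_m+d_j+1$. Since $\vartheta$ is small, $\sum_{d\ge0}(\vartheta(6R+d))^d/d!\le e^{CR\vartheta}$. Consequently
\begin{equation}\label{col1}
 1+\eta_j\le e^{CR\vartheta}\big(1+CE'\tau^{0.4d_j}\big)\qquad(j<J).
\end{equation}

For $j\ge J$, the block $\bM_{mj}-\delta_{mj}$ equals $-\tau^{d_j-d_m}W_mT_{mj}$ if $m\ge k$, and $\tau^{d_j-d_m}\bD_m^{-1}T_{mj}$ if $m<k$. We have $E\le e^{CR}$, so \eqref{cauchy} bounds the norms of these blocks by $e^{Cj}\tau^{d_j}(2\tau)^{d_m}$ and $e^{Cj}A^k\tau^{d_j-k}$, respectively. As $k\le j/4$ and $\tau$ is small,
\begin{equation}\label{col2}
 \eta_j\le\tau^{0.4j}\qquad(j\ge J).
\end{equation}

\emph{Step 3: the upper bound.} Put $\Omega=\max\{1,\log E'\}$. Hadamard's inequality for the columns, together with \eqref{col1} and \eqref{col2}, gives
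\[
 \log|\det\bM|\le n\sum_j\log(1+\eta_j)\le Cn\Big(R^2\vartheta+\Omega+\frac{\Omega^2}{\ell|\lambda|}\Big).
\]
In both of the allowed cases \eqref{Ebound} implies $\Omega\le Cr|\lambda|^{-0.9}$. Each term in the bracket is then at most $Cr^2\ell^{-1}|\lambda|^{-5/2}$. For the middle term this uses $|\lambda|^{1.6}/r\le Cr^{-0.04}\le C/\ell$. Letting the size of the section tend to infinity proves \eqref{upper}.

\emph{Step 4: the lower bound.} Let $\beta=0$ and $\lambda=r^{0.6}$. Then $\log E\le Cr^{0.46}$, whereas $\log(1/\tau)=\ell r^{0.6}/2$. So \eqref{col1} and \eqref{col2} give $\sum_j\eta_j\le\frac12$. Thus $\bM-1$ has operator norm at most $\frac12$ and trace norm at most $n/2$. It follows that $\log|\det\bM|\ge-n$.
\end{proof}

\subsection{A Phragm\'en--Lindel\"of lemma}
In the variable $\zeta=\lambda^2$ the sector of Proposition~\ref{prop:det} becomes a half-plane. Harnack's inequality there loses a factor $|\zeta|$, while \eqref{upper} gains $|\zeta|^{5/4}$.

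\begin{lem}\label{lem:PL}
Let $\zeta_1\ge10$ and let $G$ be subharmonic in the disk $B=\{|\zeta-\zeta_1|<\zeta_1-\frac12\}$. Suppose that $G(\zeta)\le|\zeta|^{-5/4}$ in $B$ and $G(\zeta_1)\ge-1/\zeta_1$. Then
\[
 \int_1^4e^{c|G(\zeta)|}\,d\zeta\le C,
\]
with constants independent of $\zeta_1$.
\end{lem}

\begin{proof}
Let $H(\zeta)=\Rea(C_1\zeta^{-1}-3\zeta^{-5/4})$. On $B$ we have $|\zeta|\ge\frac12$ and $\theta=\arg\zeta\in(-\frac\pi2,\frac\pi2)$, and
\[
 |\zeta|^{5/4}H(\zeta)=C_1|\zeta|^{1/4}\cos\theta-3\cos(5\theta/4).
\]
Since $-3\cos(5\pi/8)>1$, this is at least $1$ if $C_1$ is a large constant. Hence $H-G$ is nonnegative and superharmonic, and its value at $\zeta_1$ is at most $C/\zeta_1$. By the Riesz and Herglotz representation theorems,
\[
 H(\zeta)-G(\zeta)=\int_{\overline B}\mathcal K(\zeta,\xi)\,d\mu(\xi),\qquad\mu(\overline B)\le C/\zeta_1 .
\]
Here $\mu\ge0$, and $\mathcal K(\cdot,\xi)$ is the Poisson kernel or the Green function with pole $\xi$, normalized to equal $1$ at $\zeta_1$.

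Let $\delta$ denote the distance to $\partial B$. For $\zeta\in[1,4]$ we have $\frac12\le\delta(\zeta)\le4$, so the Poisson kernel is at most $C\zeta_1$. The Green function with pole $\xi$ is at least $\delta(\xi)/\zeta_1$ at $\zeta_1$, and at most $\frac12\log(1+4\delta(\zeta)\delta(\xi)|\zeta-\xi|^{-2})$ at $\zeta$. Treating $|\zeta-\xi|\ge\frac14$ and $|\zeta-\xi|<\frac14$ separately, we find
\[
 \mathcal K(\zeta,\xi)\le C\zeta_1\big(1+\log^+|\zeta-\xi|^{-1}\big)\qquad(1\le\zeta\le4).
\]
Thus on $[1,4]$ we have $|G(\zeta)|\le C+C\int\log^+|\zeta-\xi|^{-1}d\mu'(\xi)$ for some probability measure $\mu'$. Jensen's inequality completes the proof.
\end{proof}

For $k$ and $Y$ as in Proposition~\ref{prop:det} define
\[
 G_{k,Y}(\lambda):=\log\bigg|\frac{Z_\lambda(s)}{\Pi_k(s,\lambda)}\bigg|,\qquad s=\frac12-k+\frac{iY}\lambda .
\]
This is subharmonic in $\lambda$, because $\Pi_k$ has no zeros. By Proposition~\ref{prop:det}, the function $\ell\,G_{k,Y}(\sqrt\zeta)/(Cnr^2)$ satisfies the hypotheses of Lemma~\ref{lem:PL} with $\zeta_1=r^{1.2}$. Therefore
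\begin{equation}\label{expint}
 \int_1^2\exp\Big(\frac{c\,\ell}{nr^2}|G_{k,Y}(\lambda)|\Big)\,d\lambda\le C .
\end{equation}

\section{Proof of Proposition~\ref{prop:zeta}}\label{sec:prop}

We take $c=c_1/2$ in the definition of $\cE$ and put
\[
 F:=\cE(1)r^2\asymp(n/\ell+L\sqrt\varepsilon)\,r^2 .
\]
Since $r\ge e^\ell$, we have $Lr\log r\le CF$. Let $\lambda\in[1,2]$. Both $|Z_\lambda|$ and $\Phi_\lambda$ are invariant under conjugation, so we work in the upper half-plane. The main region is
\[
 S:=\{s=-\sigma+iy:\ |s|\le2r,\ \sigma\ge2\varepsilon r,\ y\ge2\varepsilon r\}.
\]

Let $s=-\sigma+iy$ be within distance $2$ of $S$, and let $k=\lceil\sigma\rceil$. We have $\log|\det W_m|=\lambda L(\sigma-m)$. On $[0,k]$ the function $\psi(s,\cdot)$ has size and total variation $O(r)$. Summing \eqref{pivot} over $m<k$ therefore gives
\begin{equation}\label{PiPhi}
 \log|\Pi_k(s,\lambda)|=\Phi_\lambda(s)+O(Lr+nr\log r)=\Phi_\lambda(s)+O(F).
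\end{equation}
Proposition~\ref{prop:det} with $Y=\lambda y$ now shows that
\begin{equation}\label{pointwise}
 \log|Z_\lambda(s)|\le\Phi_\lambda(s)+CF\qquad\text{within distance $2$ of $S$.}
\end{equation}
By Lemma~\ref{lem:crude}, the same bound holds for $\Rea s\ge1$. The remaining points of the half-circle $|s|=r$ fill an angle $O(\varepsilon)$, and at these points $\log|Z_\lambda|-\Phi_\lambda\le CLr^2$. This proves \eqref{circle}.

For \eqref{area}, let $\overline G(\lambda)$ be the mean of $|G_{k,Y}(\lambda)|$ over the integers $k\in[\varepsilon r,3r]$ and over $Y\in[\varepsilon r,6r]$. By convexity, \eqref{expint} holds for $\overline G$ as well. Markov's inequality gives
\begin{equation}\label{good}
 \overline G(\lambda)\le Ctnr^2/\ell
\end{equation}
outside a subset of $[1,2]$ of measure at most $e^{-t}$. Fix a $\lambda$ satisfying \eqref{good}.

Let $s_0=\frac12-k+iy$, with $k$ an integer, be within distance $1$ of $S$. On the unit disk about $s_0$, the function $\Phi_\lambda+CF-\log|Z_\lambda|$ is nonnegative by \eqref{pointwise}, and $\Phi_\lambda$ varies by $O(Lr)$. The sub-mean value inequality for $\log|Z_\lambda|$ and \eqref{PiPhi} yield
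\[
 \int_{|s-s_0|\le1}\big|\log|Z_\lambda|-\Phi_\lambda\big|\le C\big(F+|G_{k,\lambda y}(\lambda)|\big).
\]
Integrate in $y$ and sum over $k$. Every point of $S$ is then counted with weight at least $1$, so
\[
 \int_S\big|\log|Z_\lambda|-\Phi_\lambda\big|\le Cr^2\big(F+\overline G(\lambda)\big)\le C\cE(t)r^4 .
\]

The part of the disk $\{|s|\le2r\}$ with $\Rea s\ge1$ contributes $O(nr^2)$. What is left of the upper half-disk has area $O(\varepsilon r^2)$. By Lemma~\ref{lem:crude}, the function $CLr^2-\log|Z_\lambda|$ is nonnegative and superharmonic on $\{|s-1|<9r\}$, and it is $O(Lr^2)$ at the center. By the Riesz representation, its $L^2$ norm on $\{|s|\le2r\}$ is $O(Lr^3)$. The Cauchy--Schwarz inequality bounds the remaining contribution by $CL\sqrt\varepsilon\,r^4$. This proves \eqref{area}. \qed

\section{Proof of Theorem~\ref{thm:main} and its corollaries}\label{sec:thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
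By Lemma~\ref{lem:mean} and $n=6|\chi|$,
\begin{equation}\label{meanPhi}
 \frac1\pi\int_0^{2\pi}\Phi_\lambda(re^{i\theta})\,d\theta
 =\Big(\frac{\lambda L}4+(1-c_*)|\chi|\Big)r^2=\big(w(X_\lambda)+|\chi|\big)r^2 .
\end{equation}
There are $|\chi|r^2+O(|\chi|r)$ topological zeros of modulus at most $r$. Jensen's formula thus gives
\[
 \widetilde N_X(r)+|\chi|r^2=\frac1\pi\int_0^{2\pi}\log|Z_1(re^{i\theta})|\,d\theta+o(r^2),
\]
and (i) follows from \eqref{circle} and \eqref{meanPhi}.

For (ii), let $\lambda$ satisfy \eqref{area}. The counting measure of the zeros of $Z_\lambda$ is $\frac1{2\pi}\Delta\log|Z_\lambda|$. By the homogeneity of $\Phi_\lambda$,
\[
 \frac1{r^2}\sum_{Z_\lambda(\rho)=0}\varphi(\rho/r)=\frac1{2\pi}\int_\CC\Phi_\lambda\Delta\varphi+O\big(\cE(t)\|\Delta\varphi\|_\infty\big).
\]
The main term equals $\frac{\lambda L}{2\pi}\int_{\Rea s<0}\varphi+\frac{3|\chi|}\pi\int\kappa\Delta\varphi$. The topological zeros contribute
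\[
 |\chi|\int_0^\infty2x\varphi(-x)\,dx+O\big(|\chi|r^{-1}\|\varphi\|_{C^1}\big)
\]
to the left-hand side, and $\|\varphi\|_{C^1}\le C\|\Delta\varphi\|_\infty$. Subtracting gives the estimate in (ii).

For radial $\varphi$ we have $\int_0^\infty x^3\Delta\varphi\,dx=4\int_0^\infty x\varphi\,dx$. Hence \eqref{meanPhi} shows that $\frac1{2\pi}\int\Phi_\lambda\Delta\varphi=(w(X_\lambda)+|\chi|)\int_0^\infty2x\varphi\,dx$. The topological zeros account for the summand $|\chi|$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:covers}]
The cover is $\ell$-thin and $L(\widetilde X_\lambda)=d\,L(X_\lambda)$, so we may assume that $d=1$. Put $\eta=\ell^{-1/2}$ and choose radial functions with
\[
 1_{\{|s|\le1-\eta\}}\le\varphi_-\le1_{\{|s|\le1\}}\le\varphi_+\le1_{\{|s|\le1+\eta\}},
 \qquad\|\Delta\varphi_\pm\|_\infty\le C\eta^{-2}.
\]
Apply Theorem~\ref{thm:main}(ii) with $t=\sqrt\ell$. Since $|\chi|\le L/\ell$, we have $\cE(t)\le CL\ell^{-3/2}$. Therefore
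\[
 r^{-2}N_{X_\lambda}(r)=\tfrac14L(X_\lambda)+O\big(L\eta+L\ell^{-3/2}\eta^{-2}\big),
\]
which is the claim.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fixed}]
By Fatou's lemma, the set of $\lambda$ that are exceptional in Theorem~\ref{thm:main}(ii) for all large integers $r$ has measure at most $e^{-t}$. For any other $\lambda$, the estimate in (ii) holds along a sequence $r\to\infty$. Fix an admissible radial nonincreasing $\varphi$ with $\int_0^\infty2x\varphi\,dx=1$. Then
\[
 \frac1{r^2}\sum_{\rho\in\mathcal R(X_\lambda)}\varphi(\rho/r)=\int_0^2\frac{N_{X_\lambda}(rx)}{(rx)^2}\,\big(-x^2\varphi'(x)\big)\,dx ,
\]
and $-x^2\varphi'(x)\,dx$ is a probability measure. Every limit point of the left-hand side as $r\to\infty$ therefore lies between the lower and the upper limit of $N_{X_\lambda}(r)/r^2$. One of these limit points is $w(X_\lambda)+O(\cE(t))$.
\end{proof}

\end{document}
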